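\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\O}{\operatorname{O}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sq}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ud}{\,\mathrm{d}}

\begin{document}

\title[Bounded variation and decay of damped waves]
{Bounded variation and the rate of decay of damped waves}
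\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how regular a damping on a flat two-dimensional torus must be
to guarantee the rate of decay $t^{-2/3}$ known for the characteristic
function of a strip. Every non-zero bounded damping of bounded variation
gives this rate, with no geometric assumption. In particular, so does the
characteristic function of any set of finite perimeter and positive measure.
The exponent is optimal, and so is the regularity: for every $L^1$-modulus of
continuity weaker than the Lipschitz one, the rate fails for some continuous
damping with that modulus. Both results have counterparts on partially
rectangular domains, such as the Bunimovich stadium.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background, motivation and main results}

Let $M=\R^2/\Gamma$ be a flat torus, where $\Gamma$ is any lattice. By a
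\emph{damping} we mean a function $b\in L^\infty(M)$ with $b\ge0$ and
$\int_M b>0$. We consider the damped wave equation
\begin{equation}\label{wave}
u_{tt}-\Delta u+bu_t=0,\qquad u(0)=u_0\in H^2(M),\quad u_t(0)=u_1\in H^1(M).
\end{equation}
Following \cite{AL14}, we say that \eqref{wave} is \emph{stable at rate}
$t^{-\alpha}$ if all its solutions satisfy
\begin{equation}\label{rate}
\|\nabla u(t)\|+\|u_t(t)\|\le Ct^{-\alpha}
\big(\|\nabla u_1\|+\|\Delta u_0-bu_1\|\big),\qquad t>0,
\end{equation}
where the norms are those of $L^2(M)$.

If $b$ is continuous and every geodesic meets $\{b>0\}$, then the energy
decays exponentially \cite{RT74}, \cite{BLR92}. A torus, however, may carry
cylinders of closed geodesics which never see the damping, and then the decay
is only polynomial. The rate $t^{-1/2}$ was obtained, up to a logarithm, by
Liu and Rao \cite{LR05} for a square damped on a strip, and by Burq and Hitrik
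\cite{BH07} for partially rectangular domains. The logarithm is removed by the
theorem of Borichev and Tomilov \cite{BT10}. Anantharaman and L\'eautaud
\cite{AL14} showed that the rate $t^{-1/2}$ follows from observability of the
Schr\"odinger equation. By a theorem of Burq and Zworski \cite{BZ19}, it
therefore holds for every damping on a rectangular torus.

It was asked in \cite[Section 2]{AL14} whether the exponent $1/2$ is optimal,
and what the true rate is for the simplest discontinuous damping, the
characteristic function of a strip. The answer to the second question is
$t^{-2/3}$, by Nonnenmacher's appendix to \cite{AL14} and work of Stahn
\cite{St17}. More generally, a damping which is invariant in one direction and
vanishes like $x^\beta$ at the edge of a strip has the exponent
$(\beta+2)/(\beta+3)$ \cite{Kl19}, \cite{DK20}. Kleinhenz \cite{Kl22} obtained
the exponent $2/3$ for invariant dampings which are sums of squares of
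sufficiently smooth functions.

Without invariance, the known improvements of the exponent $1/2$ in the
presence of an undamped cylinder require derivatives of $b$ to be controlled
in terms of $b$ itself \cite{BH07}, \cite{AL14}, \cite{Su23}, \cite{Kl25},
\cite{DKP25}. This excludes the basic situation where a constant damping is
switched on in some region. For the characteristic function of a small disc or
square, the best published bound known to us is that of Deng \cite{De26}, who
improved $\O(t^{-1/2})$ to $\operatorname{o}(t^{-1/2})$ for every damping on
the square torus. Moreover, no monotonicity principle is available which would
allow one to compare a general region with a strip, since a stronger damping
may reflect waves instead of absorbing them.

So the problem is to decide whether the strip is the worst case, and if so, in
which class of dampings. We show that the answer is given by the space
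$\BV(M)$ of functions of bounded variation.

\begin{theorem}\label{thm.main}
Let $b$ be a damping on $M$. Assume that $b\in\BV(M)$, or more generally that
$cb_0\le b\le Cb_0$ for some $b_0\in\BV(M)$ and some $c,C>0$. Then
\begin{equation}\label{mainres}
\|(-\Delta-\lambda^2+i\lambda b)^{-1}\|=\O(\lambda^{1/2}),\qquad\lambda\to\infty,
\end{equation}
and \eqref{wave} is stable at rate $t^{-2/3}$.
\end{theorem}

The theorem applies to the characteristic function of every Lipschitz domain,
and indeed of every set of finite perimeter and positive measure, even one
with empty interior. Particular dampings may give faster decay, but the strip
shows that $2/3$ cannot be increased for the class (see Example
\ref{ex.strip}).

Recall that $b\in\BV(M)$ if and only if $\|b(\cdot+z)-b\|_{L^1}=\O(|z|)$. Our
second result says that the right-hand side cannot be enlarged by any factor
tending to infinity, however slowly.

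\begin{theorem}\label{thm.fail}
Let $\omega:(0,\infty)\to(0,\infty)$ be a non-decreasing function such that
$\omega(r)/r\to\infty$ as $r\to0+$. On every flat torus $M$ there is a
continuous damping $b$ such that
\begin{equation}\label{modulus}
\|b(\cdot+z)-b\|_{L^1(M)}\le\omega(|z|),\qquad z\in\R^2\setminus\{0\},
\end{equation}
and \eqref{wave} is not stable at rate $t^{-2/3}$.
\end{theorem}

For example, $\omega(r)=r\log(e+1/r)$ produces a damping which belongs to
$W^{s,1}(M)$ for all $s<1$. If $\omega$ is concave then $\omega(r)/r$ is
monotonic, so the two theorems combine to give a characterization.

\begin{corollary}
Let $\omega:(0,\infty)\to(0,\infty)$ be non-decreasing and concave. The
following statements are equivalent:
\begin{enumerate}[\rm(i)]
\item Equation \eqref{wave} is stable at rate $t^{-2/3}$ for every damping
$b$ such that $\|b(\cdot+z)-b\|_{L^1(M)}=\O(\omega(|z|))$ as $z\to0$.
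\item $\omega(r)=\O(r)$ as $r\to0+$.
\end{enumerate}
\end{corollary}

In Section \ref{s.rect} we transfer both theorems to the setting of
\cite{BH07}. We do not determine the worst exponent among all bounded
dampings.

\subsection{Strategy}

Let $u$ solve $(-\Delta-\lambda^2+i\lambda b)u=f$. The exponent $1/2$ comes
from treating $\lambda bu$ as an arbitrary source term in $L^2$. In Section
\ref{s.general} we show that this crude treatment is enough for
\eqref{mainres}, apart from finitely many Fourier modes which travel almost
exactly along closed geodesics.

These critical modes are handled in Section \ref{s.critical}. Let $y$ be the
coordinate along the geodesics, $x$ the transverse coordinate, and
$h=\lambda^{-1/2}$. We begin with an energy identity in $x$. This is a form of
the Morawetz method, which was applied to invariant dampings in \cite{DK20}.
Since $b$ now couples the modes, our multiplier $V$ involves all of them, with
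weights depending on $D_y$, and the task is to bound $\int b|V|^2$ in terms of
$\int b|u|^2$. There are three steps. \emph{First}, we exchange the function
of $D_y$ for a function of $D_x$, at the cost of a bounded divided difference.
This is the device by which resolvent growth is cancelled in
\cite[Section 5.2]{BCT16}. \emph{Second}, the weights are chosen so that the
new operator is a convolution in $x$ of range $\O(h)$. Such an operator
respects the weight $b$ up to the oscillation of $b$ on intervals of that
length, and these oscillations are summable when $b\in\BV$. \emph{Third}, an
inequality of large sieve type shows that $V$ is uniformly small on each of
the intervals.

Theorem \ref{thm.fail} is proved in Section \ref{s.fail} by building almost
perfect mirrors out of damping. Near a mirror we add to the trapped wave an
auxiliary wave which cancels it where the damping acts. The auxiliary wave is
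then removed by many thin damped layers placed on its approximate nodal lines,
in a way reminiscent of the Borrmann effect in X-ray diffraction. It is the
number of these layers that makes the variation large.

\subsection{Notation and conventions}

Norms without subscript are $L^2$-norms or operator norms on $L^2$. We write
$A\lesssim B$ if $A\le CB$ for a constant $C$ which does not depend on
$\lambda$ or on the function being estimated. Estimates involving $\lambda$
are asserted for all sufficiently large $\lambda$. We put
\[
P(\lambda)=-\Delta-\lambda^2+i\lambda b,\qquad D_x=-i\partial_x,\qquad
\widehat K(\xi)=\int_\R K(x)e^{-i\xi x}\ud x .
\]
Functions on $M$ are identified with $\Gamma$-periodic functions on $\R^2$,
and $K*u$ denotes convolution in the variable $x$ only. We fix an even
function $\varphi\in C_c^\infty(-2,2)$ with $0\le\varphi\le1$ and $\varphi=1$
on $[-1,1]$.

A \emph{direction} is a unit vector $e\in\R^2$. Once $e$ is chosen, $(x,y)$
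are orthonormal coordinates in which $e=(0,1)$. The direction is
\emph{rational} if it is parallel to a non-zero vector of $\Gamma$. In that
case $\Gamma$ has a basis $(0,\ell)$, $(a,a')$ with $a,\ell>0$, and
$[0,a)\times[0,\ell)$ is a fundamental domain.

\section{Preliminaries on resolvents and bounded variation}

This section collects the facts about $P(\lambda)$, functions of bounded
variation and ordinary differential equations that are used later.

\subsection{Resolvent estimates}

Here $\Delta$ may be the Laplacian on $M$ or the Dirichlet Laplacian on a
bounded domain. Its eigenfunctions are real-analytic, so none of them vanishes
almost everywhere on $\{b>0\}$. Hence $P(\lambda)$ is invertible for real
$\lambda\ne0$, and we may apply the following consequence of the
Borichev--Tomilov theorem \cite[Proposition 2.4]{AL14}.

\begin{proposition}\label{prop.AL}
Let $\alpha>0$. The damped wave equation is stable at rate $t^{-\alpha}$ if
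and only if $\|P(\lambda)^{-1}\|=\O(\lambda^{1/\alpha-1})$ as
$\lambda\to\infty$.
\end{proposition}

Taking the imaginary part of $\langle P(\pm\lambda)u,u\rangle$ gives
\begin{equation}\label{diss}
\lambda\|b^{1/2}u\|^2\le\|P(\pm\lambda)u\|\,\|u\|,\qquad\lambda>0 .
\end{equation}
We record a standard consequence.

\begin{lemma}\label{lem.test}
Let $\lambda>0$. Then
\begin{equation}\label{half}
\|P(\lambda)^{-1}b^{1/2}\|^2\le\lambda^{-1}\|P(\lambda)^{-1}\|.
\end{equation}
If $u$ is in the domain of $\Delta$ and $g=(\Delta+\lambda^2)u$ vanishes on
$\{b=0\}$, then
\begin{equation}\label{test}
\|u\|^2\le2\|P(\lambda)^{-1}\|
\Big(\lambda\int b|u|^2+\frac1\lambda\int_{\{b>0\}}\frac{|g|^2}{b}\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{diss},
$\lambda\|b^{1/2}P(-\lambda)^{-1}\|^2\le\|P(-\lambda)^{-1}\|$. Since
$P(-\lambda)=P(\lambda)^*$, this is \eqref{half}. For \eqref{test}, write
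$P(\lambda)u=b^{1/2}(i\lambda b^{1/2}u-b^{-1/2}g)$.
\end{proof}

\begin{example}\label{ex.strip}
Choose a rational direction and $0<d<a/2$. Let $b=0$ on the cylinder $|x|<d$
and $b=1$ on the rest of $M$. For large $\eta\in(2\pi/\ell)\Z$, let
$\lambda^2=\eta^2+(\pi/2d)^2$ and
\[
u=e^{i\eta y}\cos(\pi x/2d)\,\varphi\big(\lambda^{1/2}(|x|-d)_+\big),
\qquad|x|\le a/2 .
\]
Both integrals in \eqref{test} are over layers of width $\O(\lambda^{-1/2})$,
where $|u|\lesssim\lambda^{-1/2}$ and $|g|\lesssim\lambda^{1/2}$. So
$\|P(\lambda)^{-1}\|\gtrsim\lambda^{1/2}$ for these $\lambda$. This recovers
Nonnenmacher's obstruction on every flat torus.
\end{example}

\subsection{Functions of bounded variation}

Fix a direction, and let $b\in\BV(M)$. For almost every $y$ the function
$b(\cdot,y)$ has finite essential variation $\Var_Ib(\cdot,y)$ on each bounded
open interval $I$, and
\begin{equation}\label{slice}
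\int_{I'}\Var_Ib(\cdot,y)\ud y<\infty
\end{equation}
for each bounded interval $I'$ \cite[Section 3.11]{AFP00}. The hypothesis of
Theorem \ref{thm.main} will be used only through the next two lemmas. Their
conclusions are unaffected if $b$ is replaced by a comparable function, so in
their proofs we assume that $b\in\BV(M)$.

\begin{lemma}\label{lem.box}
Let $b$ be as in Theorem \ref{thm.main}. For every direction there exist a
bounded open interval $J$, a bounded set $F\subset\R$ of positive measure and
$c>0$ such that $b\ge c$ almost everywhere on $J\times F$.
\end{lemma}

\begin{proof}
For $y$ in a set of positive measure, $b(\cdot,y)$ is a non-zero function of
locally bounded variation. It has a representative which is continuous outside
a countable set. Hence $b(\cdot,y)\ge1/n$ almost everywhere on $J$, for some
integer $n\ge1$ and some interval $J$ with rational endpoints. There are only
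countably many pairs $(n,J)$, so one of them serves for a bounded set of $y$
of positive measure.
\end{proof}

\begin{lemma}\label{lem.local}
Let $b$ be as in Theorem \ref{thm.main}, and fix a rational direction. Let
$0<h<a/3$, and let $K\in L^1(\R)$ be supported in $[-2h,2h]$. Then, for
$u,V\in L^2(M)$,
\[
\|b^{1/2}V\|^2\lesssim\|\widehat K\|_\infty^2\|b^{1/2}u\|^2+\|V-K*u\|^2
+\sup_{x_0,y}\int_{x_0}^{x_0+h}|V(x,y)|^2\ud x,
\]
with a constant independent of $h$ and $K$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the supremum. For integers $0\le j\le a/h$, let
$I_j=(jh,(j+1)h)$ and $I_j^*=((j-2)h,(j+3)h)\subset(-a,2a)$. Fix $y$, and let
$\beta_j$ be the essential infimum of $b(\cdot,y)$ on $I_j^*$. Then
$b\le\beta_j+\Var_{I_j^*}b$ on $I_j$, so
\[
\int_{I_j}b|V|^2\le2\beta_j\int_{I_j}|K*u|^2
+2\|b\|_\infty\int_{I_j}|V-K*u|^2+\Lambda\Var_{I_j^*}b .
\]
On $I_j$ we have $K*u=K*(u1_{I_j^*})$. By Plancherel's theorem,
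\[
\beta_j\int_{I_j}|K*u|^2\le\|\widehat K\|_\infty^2\,\beta_j\int_{I_j^*}|u|^2
\le\|\widehat K\|_\infty^2\int_{I_j^*}b|u|^2 .
\]
No point lies in more than five of the intervals $I_j^*$. Now sum over $j$,
integrate over $y\in(0,\ell)$, and use \eqref{slice}.
\end{proof}

\subsection{Estimates in one variable}

For a fixed bounded interval $I$ we shall use the interpolation inequality
\begin{equation}\label{interp}
\|v'\|_{L^2(I)}\lesssim\mu\|v\|_{L^2(I)}+\mu^{-1}\|v''\|_{L^2(I)},\qquad\mu\ge1,
\end{equation}
and the following elementary observability estimate.

\begin{lemma}\label{lem.ode}
Let $I$ be a bounded interval, and let $F\subset I$ have positive measure.
There exist $C$ and $\mu_0\ge1$ such that
\[
\|v\|_{L^2(I)}\le C\big(\|v\|_{L^2(F)}+\mu^{-1}\|v''+\mu^2v\|_{L^2(I)}\big),
\qquad v\in H^2(I),\ \mu\ge\mu_0 .
\]
\end{lemma}

\begin{proof}
By variation of constants, $v(y)=c_+e^{i\mu y}+c_-e^{-i\mu y}+r(y)$, where
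$\|r\|_\infty\lesssim\mu^{-1}\|v''+\mu^2v\|_{L^2(I)}$. Moreover,
\[
\int_F|c_+e^{i\mu y}+c_-e^{-i\mu y}|^2\ud y
\ge\big(|F|-|\widehat{1_F}(2\mu)|\big)(|c_+|^2+|c_-|^2),
\]
and $\widehat{1_F}(2\mu)\to0$ by the Riemann--Lebesgue lemma.
\end{proof}

\section{Bounded variation: reduction to the critical modes}\label{s.general}

In this section and the next, $b$ is as in Theorem \ref{thm.main} and
$u\in H^2(M)$. We put
\begin{gather*}
f=P(\lambda)u,\qquad G=-(\Delta+\lambda^2)u=f-i\lambda bu,\\
D^2=\lambda\|b^{1/2}u\|^2+\lambda^{-1/2}\|f\|^2+\lambda^{-1}\|u\|^2 .
\end{gather*}
Since $b$ is bounded,
\begin{equation}\label{GD}
\|G\|+\|u\|+\lambda\|b^{1/2}u\|\lesssim\lambda^{1/2}D .
\end{equation}

\subsection{Localization in direction}

Given a direction and $\varepsilon\in(0,1)$, let
\[
\Phi=\varphi\big(D_x/(\varepsilon\lambda)\big),\qquad w=\Phi u .
\]
Theorem \ref{thm.main} rests on the following statement, whose proof is
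completed in Section \ref{s.critical}.

\begin{proposition}\label{prop.dir}
For every direction $e$ there exists $\varepsilon=\varepsilon_e\in(0,1)$ such
that $\|w\|^2\lesssim\lambda^{1/2}D^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The open sets $\{\theta:|\theta\cdot e^\perp|<\varepsilon_e/2\}$ cover the unit
circle, so finitely many of them do. Each frequency $\zeta$ with
$|\zeta|\le2\lambda$ then satisfies $|\zeta\cdot e^\perp|\le\varepsilon_e\lambda$
for one of these finitely many $e$. The part of $u$ with frequencies
$|\zeta|>2\lambda$ has norm at most $\lambda^{-2}\|G\|$. By Parseval's
identity, Proposition \ref{prop.dir} and \eqref{diss},
\[
\|u\|^2\lesssim\lambda^{1/2}D^2
\le\lambda^{1/2}\|f\|\,\|u\|+\|f\|^2+\lambda^{-1/2}\|u\|^2 .
\]
Hence $\|u\|\lesssim\lambda^{1/2}\|f\|$, which is \eqref{mainres}. The rate of
decay follows from Proposition \ref{prop.AL}.
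\end{proof}

From now on the direction is fixed. Let $J$ and $F$ be as in Lemma
\ref{lem.box}, and choose non-empty open intervals $J_0\Subset J_1\Subset J$.

\begin{lemma}\label{lem.tube}
For every $R>0$ there is a constant $C_R$, independent of $\varepsilon$, such
that
\[
\|w\|_{L^2(J_0\times(-R,R))}\le C_{R,\varepsilon}\lambda^{-1/2}D
+C_R\lambda^{-1}\|\partial_xw\| .
\]
\end{lemma}

\begin{proof}
We may assume that $F\subset(-R,R)$. The convolution kernel of $\Phi$ is
bounded in $L^1(\R)$, and its $L^1$-norm outside a fixed neighbourhood of $0$
is $\O(\lambda^{-1})$. By Minkowski's inequality, Lemma \ref{lem.box} and
\eqref{GD},
\begin{equation}\label{onF}
\|w\|_{L^2(J_1\times F)}\lesssim\|u\|_{L^2(J\times F)}+\lambda^{-1}\|u\|
\lesssim\lambda^{-1/2}D .
\end{equation}
Take $\chi\in C_c^\infty(J_1)$ with $\chi=1$ on $J_0$, and consider
$v=\chi(x)w$ on $\R\times(-R,R)$. Let
\[
H=(\Delta+\lambda^2)v=-\chi\Phi G+2\chi'\partial_xw+\chi''w .
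\]
The Fourier transform in $x$ satisfies
$\partial_y^2\widehat v+(\lambda^2-\xi^2)\widehat v=\widehat H$. For
$|\xi|\le\lambda/2$ we apply Lemma \ref{lem.ode} in the variable $y$. For
$|\xi|>\lambda/2$ we use $|\widehat v|\le2\lambda^{-1}|\xi\widehat v|$.
Plancherel's theorem on $\R\times(-R,R)$ gives
\[
\|v\|\le C_R\big(\|v\|_{L^2(\R\times F)}+\lambda^{-1}\|H\|
+\lambda^{-1}\|\partial_xv\|\big).
\]
The claim now follows from \eqref{onF} and \eqref{GD}.
\end{proof}

Suppose that the direction is irrational. Then every line in this direction is
dense in $M$. By compactness, the image of $J_0\times(-R,R)$ is all of $M$ for
some $R$. Since $\|\partial_xw\|\le2\varepsilon\lambda\|w\|$, Lemma
\ref{lem.tube} gives $\|w\|\lesssim\lambda^{-1/2}D$ as soon as
$4C_R\varepsilon\le1$. This proves Proposition \ref{prop.dir} for irrational
directions.

\subsection{Rational directions}

Now let the direction be rational. We expand functions on $M$ as
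\[
v(x,y)=\ell^{-1/2}\sum_{\eta\in(2\pi/\ell)\Z}v_\eta(x)e^{i\eta y}.
\]
Then $v_\eta(x+a)=e^{-i\eta a'}v_\eta(x)$ and $\|v\|^2=\sum\|v_\eta\|^2$, where
$\|v_\eta\|$ is the norm in $L^2(0,a)$. With $E_\eta=\lambda^2-\eta^2$ we have
\begin{equation}\label{modes}
-u_\eta''-E_\eta u_\eta=G_\eta,\qquad-w_\eta''-E_\eta w_\eta=(\Phi G)_\eta,
\end{equation}
and $\|(\Phi G)_\eta\|\le\|G_\eta\|$. We call a mode \emph{critical} if it
belongs to
\[
\cC=\{\eta:|E_\eta|<\lambda^{1/2}\}.
\]

\begin{lemma}\label{lem.noncrit}
There exists $\varepsilon\in(0,1)$ such that
\begin{gather}
\sum_{|E_\eta|\le\varepsilon^2\lambda^2/4}\|u_\eta\|_{L^2(J_0)}^2
\lesssim\lambda^{-1}D^2,\label{obs}\\
\sum_{\eta\notin\cC}\|w_\eta\|^2\lesssim\lambda^{1/2}D^2 .\label{noncrit}
\end{gather}
\end{lemma}

\begin{proof}
In the first part of the proof the constants $C$ do not depend on
$\varepsilon$. Apply Lemma \ref{lem.ode} to $J_0$ and an interval containing
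$J_0\cup[0,a]$. If $E_\eta=k^2$ with $k\ge\mu_0$, then
\begin{equation}\label{crude}
\|w_\eta\|\le C\big(\|w_\eta\|_{L^2(J_0)}+k^{-1}\|G_\eta\|\big).
\end{equation}
Integration by parts in \eqref{modes} shows that
$\|w_\eta'\|^2\le E_\eta\|w_\eta\|^2+\|G_\eta\|\|w_\eta\|$ for every $\eta$.
Also $\|w_\eta'\|\le2\varepsilon\lambda\|w_\eta\|$. So, for $k\ge\mu_0$,
\[
\|w_\eta'\|\le\min(k,2\varepsilon\lambda)\|w_\eta\|+\|G_\eta\|
\le C\big(\varepsilon\lambda\|w_\eta\|_{L^2(J_0)}+\|G_\eta\|\big),
\]
while $\|w_\eta'\|\le C(\|u_\eta\|+\|G_\eta\|)$ for $E_\eta<\mu_0^2$. Summing
the squares gives
\[
\|\partial_xw\|\le C\varepsilon\lambda\|w\|_{L^2(J_0\times(0,\ell))}
+C\lambda^{1/2}D .
\]
We insert this in Lemma \ref{lem.tube} with $R=\ell$, and fix $\varepsilon$ so
small that the first term can be absorbed. The result is
\begin{equation}\label{obsw}
\sum_\eta\|w_\eta\|_{L^2(J_0)}^2\lesssim\lambda^{-1}D^2 .
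\end{equation}

The function $u_\eta-w_\eta$ contains only frequencies
$|\xi|\ge\varepsilon\lambda$. If $|E_\eta|\le\varepsilon^2\lambda^2/4$, it
follows that $\|u_\eta-w_\eta\|\lesssim\lambda^{-2}\|G_\eta\|$. Thus
\eqref{obsw} implies \eqref{obs}. To obtain \eqref{noncrit}, use \eqref{crude}
and \eqref{obsw} when $E_\eta\ge\lambda^{1/2}$, and use
$\|w_\eta\|\le|E_\eta|^{-1}\|G_\eta\|$ when $E_\eta\le-\lambda^{1/2}$.
\end{proof}

\section{Bounded variation: the critical modes}\label{s.critical}

We keep the rational direction and the number $\varepsilon$ of Lemma
\ref{lem.noncrit}. Since $\|w_\eta\|\le\|u_\eta\|$, the next result and
\eqref{noncrit} complete the proof of Proposition \ref{prop.dir}.

\begin{proposition}\label{prop.crit}
One has $\sum_{\eta\in\cC}\|u_\eta\|^2\lesssim\lambda^{1/2}D^2$.
\end{proposition}

\subsection{A weighted energy}

We may assume that $\cC$ is not empty. Let $h=\lambda^{-1/2}$. Observe that
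\begin{equation}\label{gap}
|E_\eta-E_{\eta'}|\ge\frac{2\pi}{\ell}(|\eta|+|\eta'|),\qquad|\eta|\ne|\eta'| .
\end{equation}
Hence $\cC=\{\pm\eta_0\}$ for some $\eta_0\ge\lambda/2$, and
$|E_\eta|\gtrsim h^{-2}$ for all $\eta\notin\cC$. Let
\[
\cP=\{\eta\notin\cC:E_\eta>0\},\qquad k_\eta=\max(E_\eta,0)^{1/2},\qquad
\kappa=\max(-E_{\eta_0},0)^{1/2}.
\]
Put $\kappa_\eta=\kappa$ on $\cC$ and $\kappa_\eta=0$ on $\cP$. On
$\cC\cup\cP$ we then have $E_\eta=k_\eta^2-\kappa_\eta^2$ and
$k_\eta\kappa_\eta=0$. Moreover,
\begin{equation}\label{sizes}
\kappa^2h\le1,\qquad\text{and}\qquad hk_\eta\gtrsim1\quad\text{for }\eta\in\cP .
\end{equation}

Fix an even Schwartz function $\rho\ge0$ such that $\rho\ge1$ on $[-1,1]$ and
$\widehat\rho$ is supported in $[-1,1]$. Let $\gamma=\rho*(1+|\cdot|)^{-1}$.
This function is even and comparable to $(1+|\cdot|)^{-1}$, its derivative is
bounded, and its Fourier transform is supported in $[-1,1]$. Our weights are
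\[
m(\xi)=h\,\gamma(h\xi)\,\varphi\big(4\xi/(\varepsilon\lambda)\big),\qquad
m_\eta=m(k_\eta).
\]
The function $m$ is even, it vanishes for $|\xi|\ge\varepsilon\lambda/2$, and
\begin{equation}\label{m}
0\le m(\xi)\lesssim\frac{h}{1+h|\xi|},\qquad|m'(\xi)|\lesssim h^2,\qquad
m_{\eta_0}\gtrsim h .
\end{equation}
With all sums taken over the finite set $\cC\cup\cP$, define
\begin{align*}
q(x)&=\sum m_\eta\big(|u_\eta'(x)|^2+|E_\eta||u_\eta(x)|^2\big),\qquad
Q=\max_xq(x),\\
V_\pm(x,y)&=\ell^{-1/2}\sum m_\eta\big(u_\eta'(x)\pm\kappa_\eta u_\eta(x)\big)
e^{i\eta y}.
\end{align*}

\begin{lemma}\label{lem.energy}
One has $Q\lesssim D^2+\int_M|G|\big(|V_+|+|V_-|\big)$.
\end{lemma}

\begin{proof}
The functions
$q_\pm=\sum m_\eta(|u_\eta'\pm\kappa_\eta u_\eta|^2+k_\eta^2|u_\eta|^2)$ are
non-negative, absolutely continuous and $a$-periodic, and $q_++q_-=2q$. By
\eqref{modes},
\[
q_\pm'=\pm2\kappa\sum_{\eta\in\cC}m_\eta|u_\eta'\pm\kappa u_\eta|^2
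-2\Re\int_0^\ell G\,\overline{V_\pm}\ud y .
\]
The first term has a fixed sign. Integrate $q_+'$ from a maximum of $q_+$ to
the next minimum, and $q_-'$ from a minimum of $q_-$ to the next maximum. This
gives
\[
\max q_\pm\le\min q_\pm+2\int_M|G||V_\pm| .
\]
It remains to show that $\int_{J_0}q\lesssim D^2$. By \eqref{modes} and
\eqref{interp} with $\mu^2=|E_\eta|+\lambda$,
\[
\|u_\eta'\|_{L^2(J_0)}^2\lesssim(|E_\eta|+\lambda)\|u_\eta\|_{L^2(J_0)}^2
+\lambda^{-1}\|G_\eta\|^2 .
\]
If $\eta\in\cC\cup\cP$ and $m_\eta\ne0$, then
$|E_\eta|\le\varepsilon^2\lambda^2/4$, and
$m_\eta(|E_\eta|+\lambda)\lesssim\lambda$ by \eqref{m}. So the required bound
follows from \eqref{obs} and \eqref{GD}.
\end{proof}

\subsection{Estimates for the multiplier}

The next two lemmas bound the two error terms which arise when Lemma
\ref{lem.local} is applied to $V_\pm$.

\begin{lemma}\label{lem.exchange}
There are functions $K_\pm\in C_c^\infty(\R)$, supported in $[-2h,2h]$, such
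that $\|\widehat{K_\pm}\|_\infty\lesssim1$ and
\[
\|V_\pm-K_\pm*u\|^2\lesssim\lambda^{-1}(D^2+Q).
\]
\end{lemma}

\begin{proof}
Let $\tau_\pm(\xi)=(i\xi\pm\kappa)m(\xi)$. The factor
$(i\xi\pm\kappa)h\gamma(h\xi)$ is uniformly bounded, and it is the Fourier
transform of a distribution supported in $[-h,h]$. The other factor
$\varphi(4\xi/(\varepsilon\lambda))$ is the Fourier transform of a Schwartz
function. Multiplication by $\varphi(2x/h)$ changes that function by
$\O((\lambda h)^{-2})=\O(\lambda^{-1})$ in $L^1$. Let $K_\pm$ be the
convolution of the distribution with the truncated function. Then
$\|\widehat{K_\pm}\|_\infty\lesssim1$ and
\begin{equation}\label{ex1}
\|\tau_\pm(D_x)u-K_\pm*u\|\lesssim\lambda^{-1}\|u\|\le\lambda^{-1/2}D .
\end{equation}

Next, define $\widetilde V_\pm$ in the same way as $V_\pm$, but with $\kappa$
in place of every $\kappa_\eta$. For $\eta\in\cC\cup\cP$, \eqref{m} gives
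\[
|(i\xi\pm\kappa)(m(\xi)-m_\eta)|\lesssim h^2(|\xi|+\kappa)\big||\xi|-k_\eta\big|
\le2h^2|\xi^2-E_\eta| .
\]
The last inequality holds because $\kappa\le k_\eta$ if $E_\eta\ge0$, while
$k_\eta=0$ and $E_\eta=-\kappa^2$ otherwise. For $\eta\notin\cC\cup\cP$ we have
$-E_\eta\gtrsim h^{-2}$, so $|\tau_\pm(\xi)|\lesssim h^2|\xi^2-E_\eta|$. Since
$\xi^2-E_\eta$ is the symbol of $-\Delta-\lambda^2$, Parseval's identity yields
\begin{equation}\label{ex2}
\|\widetilde V_\pm-\tau_\pm(D_x)u\|\lesssim h^2\|G\|\lesssim\lambda^{-1/2}D .
\end{equation}
Finally, by \eqref{sizes} and \eqref{m},
\[
\|V_\pm-\widetilde V_\pm\|^2=\kappa^2\sum_{\eta\in\cP}m_\eta^2\|u_\eta\|^2
\lesssim\kappa^2h^3\sum_{\eta\in\cP}m_\eta k_\eta^2\|u_\eta\|^2\lesssim h^2Q .
\]
Together with \eqref{ex1} and \eqref{ex2}, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem.sieve}
Uniformly in $y$ and in the interval $I=[x_0,x_0+h]$,
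\[
\int_I|V_\pm(x,y)|^2\ud x\lesssim\lambda^{-1}(D^2+Q).
\]
\end{lemma}

\begin{proof}
For each of the two critical modes,
$|m_\eta(u_\eta'\pm\kappa u_\eta)|^2\lesssim hQ$ pointwise, so they contribute
$\O(h^2Q)$. Let $\cP'=\{\eta\in\cP:m_\eta\ne0\}$. We claim that, for all
complex numbers $z_\eta$,
\begin{equation}\label{sieve}
\int_I\Big|\sum_{\eta\in\cP'}m_\eta z_\eta e^{ik_\eta x}\Big|^2\ud x
\lesssim h^2\sum_{\eta\in\cP'}m_\eta|z_\eta|^2 .
\end{equation}
Majorize $1_I$ by $\rho((x-x_0)/h)$ and expand the square. Only pairs with
$|k_\eta-k_{\eta'}|\le1/h$ contribute. So the left-hand side is at most
$Ch\sum n_\eta m_\eta^2|z_\eta|^2$, where $n_\eta$ is the number of such
$\eta'\in\cP'$. These $\eta'$ satisfy
$|E_{\eta'}-E_\eta|\le\lambda(1+2hk_\eta)$ and $|\eta'|\ge\lambda/2$. By
\eqref{gap}, $n_\eta\lesssim1+hk_\eta$. Thus $n_\eta m_\eta\lesssim h$, which
proves \eqref{sieve}. By conjugation, \eqref{sieve} also holds with
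$e^{-ik_\eta x}$.

For $\eta\in\cP'$, $k=k_\eta$ and $x\in I$, equation \eqref{modes} gives
\begin{multline*}
u_\eta'(x)=u_\eta'(x_0)\cos k(x-x_0)-ku_\eta(x_0)\sin k(x-x_0)\\
-\int_{x_0}^xG_\eta(s)\cos k(x-s)\ud s .
\end{multline*}
Multiply by $m_\eta e^{i\eta y}$ and sum over $\cP'$. By \eqref{sieve}, the
first two terms produce a function with norm $\O(hQ^{1/2})$ in $L^2(I)$. By
Minkowski's inequality and \eqref{sieve}, the third produces a function with
norm at most
\[
Ch\int_I\Big(\sum m_\eta|G_\eta(s)|^2\Big)^{1/2}\ud s\lesssim h^2\|G\|
\lesssim\lambda^{-1/2}D .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.crit}]
Lemmas \ref{lem.local}, \ref{lem.exchange} and \ref{lem.sieve} give
\[
\lambda\|b^{1/2}V_\pm\|^2\lesssim D^2+Q .
\]
Also $\|V_\pm\|^2\lesssim hQ$, because $m_\eta\lesssim h$. Since
$h\|f\|^2\le D^2$, it follows that
\[
\int_M|G||V_\pm|\le\|f\|\,\|V_\pm\|+\lambda\|b^{1/2}u\|\,\|b^{1/2}V_\pm\|
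\lesssim D(D^2+Q)^{1/2}.
\]
By Lemma \ref{lem.energy}, $Q\lesssim D^2+DQ^{1/2}$, and so $Q\lesssim D^2$.
For $\eta\in\cC$ we have $m_\eta\gtrsim h$, and therefore
$\|u_\eta'\|_\infty^2\lesssim\lambda^{1/2}D^2$. Now \eqref{obs} gives
\[
\|u_\eta\|^2\lesssim\|u_\eta\|_{L^2(J_0)}^2+\|u_\eta'\|_\infty^2
\lesssim\lambda^{1/2}D^2 .\qedhere
\]
\end{proof}

\section{Unbounded variation: failure of the rate}\label{s.fail}

In this section we prove Theorem \ref{thm.fail} by constructing test functions
for \eqref{test}. Let $\T=\R/2\pi\Z$. At the transverse scale $\lambda^{-1/2}$,
waves close to a closed geodesic are governed by the operator
$S=i\partial_y+\partial_s^2$ on $\R\times\T$. It acts on Fourier series by
\[
S\sum U_n(s)e^{-iny}=\sum\big(U_n''(s)+nU_n(s)\big)e^{-iny}.
\]
We shall see that, for a suitable damping, the bracket in \eqref{test} is
controlled by
\[
\cJ(U)=\int_{\R\times\T}\big(|SU||U|+|SU|^2\big).
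\]

\subsection{A model problem}

Let $\Sq$ be the set of squarefree positive integers. The numbers $\sqrt n$,
$n\in\Sq$, are linearly independent over the rationals \cite{Be40}. So
Kronecker's theorem has the following consequence.
\begin{itemize}
\item[(K)] If $B\subset\Sq$ is finite and $s$ runs over any half-line, then
the points $(\sqrt n\,s)_{n\in B}$ are dense in $\T^B$.
\end{itemize}
The next proposition says that a linear profile can be brought to rest at
arbitrarily small cost.

\begin{proposition}\label{prop.mirror}
Let $\delta>0$. There is a finite sum $U=\sum U_n(s)e^{-iny}$, with real
coefficients $U_n\in C^\infty(\R)$, such that $\cJ(U)<\delta$ and
\begin{equation}\label{far}
U(s,y)=\begin{cases}0,&s\le-R,\\
s+\sum_{n\in B}a_n\cos(\sqrt n\,s+\theta_n)e^{-iny},&s\ge R,\end{cases}
\end{equation}
for some $R>0$, some finite set $B\subset\Sq$ and some $a_n,\theta_n\in\R$.
\end{proposition}

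The proof depends on two properties of $\Sq$, which come from the inequalities
$\sum_pp^{-2}<1/2<6/\pi^2$. Here $p$ runs over the primes.

\begin{lemma}\label{lem.window}
There is a function $W(y)=\sum W_ne^{-iny}$ on $\T$, supported in
$[-\pi/2,\pi/2]$, such that $W_n\in\R$, $\sum|W_n|<\infty$, $W_0=1$, and
$W_n=0$ whenever $|n|\notin\Sq\cup\{0\}$.
\end{lemma}

\begin{proof}
Consider the convolution, over all primes $p$, of the uniform probability
measures on $[-\pi/p^2,\pi/p^2]$. It is supported in $[-\pi/2,\pi/2]$, because
$\sum_pp^{-2}<1/4+(\pi^2/8-1)<1/2$. Its Fourier coefficients are
\[
W_n=\prod_p\frac{\sin(\pi n/p^2)}{\pi n/p^2},\qquad n\ne0 .
\]
They are $\O(n^{-2})$, and they vanish if $p^2$ divides $n$ for some $p$.
\end{proof}

\begin{lemma}\label{lem.runge}
Let $I$ be a bounded interval and $H=I\times[-\pi/2,\pi/2]$. The closed linear
span in $L^2(H)$ of the functions $e^{\pm i\sqrt n\,s-iny}$, $n\in\Sq$,
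contains $e^{i\xi s-i\xi^2y}$ for every $\xi\in\R$.
\end{lemma}

\begin{proof}
Suppose that $\psi\in L^2(H)$ annihilates the span. It suffices to show that
the entire functions
\[
\zeta\mapsto\int_H\psi\cos(s\sqrt\zeta)\,e^{-i\zeta y},\qquad
\zeta\mapsto\int_H\psi\,\frac{\sin(s\sqrt\zeta)}{\sqrt\zeta}\,e^{-i\zeta y}
\]
vanish identically. Let $\Psi$ be either of them. Then $\Psi=0$ on $\Sq$, and
\[
\log|\Psi(\zeta)|\le\frac\pi2|\Im\zeta|+C|\zeta|^{1/2}+C .
\]
If $\Psi\not\equiv0$, Carleman's formula for the right half-plane
\cite[Section 3.7]{Ti39} gives
\begin{multline*}
\sum_{n\in\Sq,\,n\le r}\Big(\frac1n-\frac n{r^2}\Big)
\le\frac1{\pi r}\int_{-\pi/2}^{\pi/2}\log|\Psi(re^{i\theta})|\cos\theta\ud\theta\\
+\frac1{2\pi}\int_1^r\Big(\frac1{t^2}-\frac1{r^2}\Big)
\log|\Psi(it)\Psi(-it)|\ud t+\O(1)
\end{multline*}
as $r\to\infty$. The right-hand side is at most $\frac12\log r+\O(1)$. Since
$\Sq$ has density $6/\pi^2$, the left-hand side is asymptotic to
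$(6/\pi^2)\log r$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.mirror}]
\emph{Step 1: bending the profile.} Fix a real function
$\sigma\in C^\infty(\R)$ with $\sigma(s)=0$ for $s\le1$ and $\sigma(s)=s$ for
$s\ge2$. For $L\ge1$ let
\[
A(s)=L\sigma(s/L),\qquad g=A'',\qquad H=[L,2L]\times[-\pi/2,\pi/2].
\]
In Steps 1 and 2, implied constants do not depend on $L$. The function $g$ is
supported in $[L,2L]$, and
$\|g\|_{L^2}^2+\|g\|_\infty+\|g'\|_{L^1}\lesssim1/L$. For $n\ne0$ we solve
$v_n''+nv_n=g$ by
\[
v_n(s)=\begin{cases}
\displaystyle\frac1{\sqrt n}\int_{-\infty}^s\sin\big(\sqrt n(s-r)\big)g(r)\ud r,&n>0,\\[3mm]
\displaystyle-\frac1{2\sqrt{|n|}}\int_\R e^{-\sqrt{|n|}\,|s-r|}g(r)\ud r,&n<0 .
\end{cases}
\]
Then $\|v_n\|_\infty\lesssim1/L$ uniformly in $n$; for $n>0$ this follows from
one integration by parts. For $k\ge1$ let
\[
W^{(k)}=\sum_{|n|\le k}W_ne^{-iny},\qquad
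v^{(k)}=\sum_{0<|n|\le k}W_nv_n(s)e^{-iny}.
\]
Then $S(A+v^{(k)})=gW^{(k)}$, and $|v^{(k)}|\le C/L$ uniformly in $k$.

\emph{Step 2: cancellation on $H$.} Choose $\tilde\sigma\in C_c^\infty(\R)$
equal to $\sigma$ on $[1,2]$, and let $A_1(s)=L\tilde\sigma(s/L)$. The function
\[
Z(s,y)=\frac1{2\pi}\int_\R e^{i\xi s-i\xi^2y}\widehat{A_1}(\xi)\ud\xi
\]
belongs to the closed span in Lemma \ref{lem.runge}, and
$\|Z(\cdot,y)-A_1\|_{L^2(\R)}\le|y|\,\|A_1''\|_{L^2(\R)}\lesssim|y|L^{-1/2}$.
Hence there is a finite linear combination $Y$ of the functions
$e^{\pm i\sqrt n\,s-iny}$, $n\in\Sq$, such that
\begin{equation}\label{cancel}
\|A+Y\|_{L^2(H)}\lesssim L^{-1/2}.
\end{equation}
Replacing $Y$ by $\frac12\big(Y(s,y)+\overline{Y(s,-y)}\big)$, we may assume
that its Fourier coefficients in $y$ are real. Note that $SY=0$, that $Y$ and
$\partial_sY$ are bounded, and that $Y$ does not depend on $k$.

Let $U^1=A+v^{(k)}+Y$. Then
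\[
\cJ(U^1)\le\int_{[L,2L]\times\T}
\Big(|gW^{(k)}|\big(|A+Y|+C/L\big)+|gW^{(k)}|^2\Big).
\]
As $k\to\infty$, $gW^{(k)}$ converges uniformly to $gW$, which is supported in
$H$. By \eqref{cancel} and the Cauchy--Schwarz inequality, the limit of the
right-hand side is $\O(1/L)$. We fix $L$, and then $k$, so that
$\cJ(U^1)<\delta/3$.

\emph{Step 3: the decaying modes.} Let $U^2$ be obtained from $U^1$ by
multiplying the terms with $n<0$ by $\varphi(s/r)$, where $r>2L$. The
difference $SU^2-SU^1$ is supported in $r\le|s|\le2r$. There it is
$\O(e^{-r})$, while $SU^1=0$ and $U^2=\O(r)$. We fix $r$ so large that
$\cJ(U^2)<2\delta/3$. For $s\le-2r$ we have $U^2=Y$. For $s\ge2r$, $U^2$ has
the form required in \eqref{far}, since its coefficients are real and only
indices in $\Sq\cup\{0\}$ remain.

\emph{Step 4: removing $Y$.} We can write
$Y=\sum c_n\sin(\sqrt n\,s+\vartheta_n)e^{-iny}$ with real $c_n,\vartheta_n$.
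Let $0<\epsilon<1$ and let $\nu$ be a positive integer. By (K) there are
points $s_1,\dots,s_\nu<-2r-1$, at mutual distances greater than $1$, such
that $|Y(s_j,y)|\le\epsilon$ for all $y$. Let $\chi:\R\to[0,1]$ be smooth,
with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and put
\[
\Theta(s)=\frac1\nu\sum_{j=1}^\nu\chi\Big(\frac{s-s_j}{\epsilon}\Big),\qquad
U=\Theta U^2 .
\]
Then $U$ satisfies \eqref{far} for some $R$, and $U=U^2$ for $s\ge-2r$. For
$s\le-2r$, $SU=2\Theta'\partial_sY+\Theta''Y$ vanishes outside the layers
$s_j\le s\le s_j+\epsilon$. In each layer $|Y|\le C\epsilon$, so
$|U|\le C\epsilon$ and $|SU|\le C/(\nu\epsilon)$, with $C$ independent of
$\epsilon$ and $\nu$. Therefore
\[
\cJ(U)\le\cJ(U^2)+C\Big(\epsilon+\frac1{\nu\epsilon}\Big).
\]
It remains to choose $\epsilon$ small, and then $\nu$ large.
\end{proof}

\subsection{Construction of the damping}

We now trap a wave between two copies of the model, and repeat this in
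disjoint cylinders at increasing frequencies.

\begin{proof}[Proof of Theorem \ref{thm.fail}]
A dilation of $M$ only replaces $\omega$ by another function with the same
properties. So we may choose a rational direction and assume that $\ell=2\pi$.
Then $M$ contains the cylinder $(0,a)\times\T$. Choose disjoint intervals
$I_j=(x_j-2d_j,x_j+2d_j)\subset(0,a)$, $j\ge1$. Fix $j$, and apply Proposition
\ref{prop.mirror} with $\delta=4^{-j}d_j^3$.

Let $\Sigma=[-R,R+1]\times\T$. Take $\psi\in C_c^\infty(-R-2,R+2)$ with
$0\le\psi\le1$ and $\psi=1$ on $[-R,R+1]$. For $\epsilon>0$ define
\[
\beta(s,y)=\psi(s)\min\Big(1,\frac{|SU|+\epsilon}{|U|+\epsilon}\Big).
\]
This function is Lipschitz, $0\le\beta\le1$, and $\beta$ has a positive lower
bound on $\Sigma$. Moreover $\beta|U|^2\le\psi\,(|SU|+\epsilon)|U|$, and
$|SU|^2/\beta\le|SU|^2+|SU|(|U|+\epsilon)$ on $\Sigma$. So we can fix
$\epsilon$ such that
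\begin{equation}\label{cost}
\int_{\R\times\T}\beta|U|^2+\int_\Sigma\frac{|SU|^2}{\beta}<2\delta .
\end{equation}

By (K) there is a sequence of numbers $X\to\infty$ along which
$\sqrt n\,X+\theta_n\to0$ in $\T$ for every $n\in B$. For large $X$ in this
sequence, put
\begin{gather*}
N=\lceil X^2/(2d_j^2)\rceil,\qquad\mu=\sqrt{2N},\qquad E=(\pi/2X)^2,\qquad
\lambda^2=N^2+2NE,\\
S_X=S+E+\frac1{2N}\partial_y^2,\qquad
\xi_n=\Big(n+E-\frac{n^2}{2N}\Big)^{1/2}\quad(n\in B).
\end{gather*}
Then $X/\mu\to d_j$, $\mu^2/\lambda\to2$, and $\xi_n=\sqrt n+\O(X^{-2})$. The
function
\[
Z_X(s,y)=\frac{2X}{\pi}\sin\frac{\pi s}{2X}
+\sum_{n\in B}a_n\cos\big(\xi_n(s-X)\big)e^{-iny}
\]
satisfies $S_XZ_X=0$, and it is even about $s=X$. By \eqref{far} and the choice
of $X$, it converges to $U$ in $C^2([R,R+2]\times\T)$. With $\chi$ as in Step 4
above, let
\[
U_X=\big(1-\chi(s-R)\big)U+\chi(s-R)Z_X .
\]
Then $S_XU_X$ is supported in $\Sigma$ and converges uniformly to $SU$. Also
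$U_X\to U$ uniformly on the support of $\beta$. So, for large $X$,
\eqref{cost} remains true with $U_X$ and $S_XU_X$ in place of $U$ and $SU$.

Define, on $I_j\times\T$,
\[
u_j(x,y)=e^{iNy}U_X\big(X-\mu|x-x_j|,y\big),\qquad
b_j(x,y)=2^{-j}\beta\big(X-\mu|x-x_j|,y\big).
\]
For large $X$ both functions have compact support in $I_j\times\T$, and we
extend them by zero to $M$. The function $u_j$ is smooth, because $Z_X$ is even
about $s=X$. A direct calculation gives
\[
g_j:=(\Delta+\lambda^2)u_j=\mu^2e^{iNy}(S_XU_X)\big(X-\mu|x-x_j|,y\big).
\]
Thus $g_j=0$ where $b_j=0$, and
\begin{equation}\label{upper}
\lambda\int b_j|u_j|^2+\frac1\lambda\int_{\{b_j>0\}}\frac{|g_j|^2}{b_j}
\le C2^j\mu\delta=C2^{-j}\mu d_j^3 .
\end{equation}
On the other hand, the term of $Z_X$ with $n=0$, on $X/2\le s\le X$, shows that
\begin{equation}\label{lower}
\|u_j\|^2\ge cX^3/\mu\ge c'\mu^2d_j^3 .
\end{equation}
The constants in \eqref{upper} and \eqref{lower} are absolute.

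There is a constant $C_j$, independent of $X$, such that
$\|\nabla b_j\|_{L^1}\le C_j$ and $2\|b_j\|_{L^1}\le C_j/\mu$. Hence
\[
\|b_j(\cdot+z)-b_j\|_{L^1}\le C_j\min(|z|,1/\mu).
\]
Choose $r_j>0$ such that $C_jr\le2^{-j}\omega(r)$ for $0<r\le r_j$. Now fix $X$
so large that all the statements above hold, that $\lambda_j:=\lambda\ge j$,
and that $C_j/\mu\le2^{-j}\omega(r_j)$. Since $\omega$ is non-decreasing,
$\|b_j(\cdot+z)-b_j\|_{L^1}\le2^{-j}\omega(|z|)$ for all $z\ne0$.

The series $b=\sum_jb_j$ converges uniformly, so $b$ is a continuous damping
satisfying \eqref{modulus}. On $I_j\times\T$ we have $b=b_j$. Therefore
\eqref{test}, \eqref{upper} and \eqref{lower} give
\begin{equation}\label{blow}
\|P(\lambda_j)^{-1}\|\ge c\,2^j\lambda_j^{1/2},\qquad j\ge1 .
\end{equation}
By Proposition \ref{prop.AL}, \eqref{wave} is not stable at rate $t^{-2/3}$.
\end{proof}

\begin{remark}\label{rem.add}
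The intervals $I_j$ can be placed in any given subinterval of $(0,a)$, and
\eqref{blow} holds for every damping which agrees with $b$ on
$\bigcup_jI_j\times\T$. In particular, the rate can fail for a damping which
equals $1$ outside an arbitrarily thin cylinder.
\end{remark}

\section{Partially rectangular domains}\label{s.rect}

In this section $\Omega\subset\R^2$ is a bounded domain containing the
rectangle $\Pi=(0,a)\times(0,\pi)$, and the two sides $(0,a)\times\{0,\pi\}$
lie in $\partial\Omega$. The Bunimovich stadium is the standard example. We
impose Dirichlet boundary conditions, so the data in \eqref{rate} now satisfy
$u_0,u_1\in H_0^1(\Omega)$ and $\Delta u_0\in L^2(\Omega)$. As in \cite{BH07},
the damping is assumed to act near the non-rectangular part: for some $c>0$ and
$0<d<a/2$,
\begin{equation}\label{wings}
b\ge c\quad\text{on }\Omega\setminus\big([d,a-d]\times(0,\pi)\big).
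\end{equation}

\begin{theorem}\label{thm.rect}
Let $0\le b\in L^\infty(\Omega)$ satisfy \eqref{wings}, and assume that
$b|_\Pi\in\BV(\Pi)$. Then the damped wave equation on $\Omega$ is stable at
rate $t^{-2/3}$.
\end{theorem}

\begin{proof}
We cut off the non-rectangular part, as in \cite{BH07}. Let
$u\in H_0^1(\Omega)$ and $P(\lambda)u=f\in L^2(\Omega)$. Take
$\chi\in C_c^\infty(0,a)$ equal to $1$ near $[d,a-d]$, and let $v=\chi(x)u$ on
$\Pi$. Then $v\in H_0^1(\Pi)$, and
\[
P(\lambda)v=\chi f-2\chi'\partial_xu-\chi''u=\chi f+b^{1/2}f_1,
\]
where $f_1$ is supported where $\chi'$ is. Let
$\psi\in C_c^\infty((0,d)\cup(a-d,a))$ be real and equal to $1$ on the support
of $\chi'$. Testing the equation for $u$ against $\psi(x)^2u1_\Pi$ and using
\eqref{wings} gives
$\|\psi\nabla u\|_{L^2(\Pi)}^2\lesssim\lambda^2\|b^{1/2}u\|^2+\|f\|^2$. Hence
\[
\|f_1\|^2\lesssim\lambda^2\|b^{1/2}u\|^2+\|f\|^2 .
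\]
Extend $v$, $\chi f$ and $f_1$ by odd reflections, and $b|_\Pi$ by even
reflections, to the torus $\R^2/(2a\Z\times2\pi\Z)$. The extension of $v$
belongs to $H^2$, as its sine series shows, and the extension of $b$ is a
damping of bounded variation. By \eqref{mainres} and \eqref{half} on this
torus, $\|v\|^2\lesssim\lambda\|f\|^2+\lambda^{-1/2}\|f_1\|^2$. Using
\eqref{wings} and \eqref{diss} on $\Omega$, we obtain
\[
\|u\|^2\lesssim\|v\|^2+\|b^{1/2}u\|^2
\lesssim\lambda\|f\|^2+\lambda^{1/2}\|f\|\,\|u\| .
\]
So $\|u\|\lesssim\lambda^{1/2}\|f\|$, and Proposition \ref{prop.AL} applies.
\end{proof}

\begin{remark}
Bounded variation is the threshold in Theorem \ref{thm.rect} as well. Since the
coefficients $U_n$ in Proposition \ref{prop.mirror} are real, the dampings
$b_j$ of Section \ref{s.fail} are even in $y$. The functions
$u_j(x,y)-u_j(x,-y)$ vanish for $y=0$ and $y=\pi$, and their two terms are
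orthogonal on the cylinder when $N$ is large. So their restrictions to $\Pi$
satisfy \eqref{upper} and \eqref{lower} with other absolute constants. Place
all the intervals $I_j$ in a compact subset of $(d,a-d)$, and add to
$\sum_jb_j$ a smooth damping which satisfies \eqref{wings} and vanishes on
$\bigcup_jI_j\times(0,\pi)$. As in Remark \ref{rem.add}, \eqref{blow} then
holds on $\Omega$.
\end{remark}

\end{document}
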